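# A uniform Neumann–Zagier estimate for Dehn fillings along slopes longer than 2π

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fill cusps of a hyperbolic 3-manifold along slopes longer than 2π. We show that the volume lost agrees with the Neumann–Zagier term up to an explicit universal factor. This factor tends to 1 as the shortest slope grows, uniformly over all manifolds. We also lower the exponent in the Futer–Kalfagianni–Purcell volume bound from 3/2 to 1, and show that the ratio of volumes stays away from 0 as the slope length approaches 2π.

## 1. Introduction

Let $M$ be an orientable, complete, finite-volume hyperbolic 3-manifold. Let $C_1,\dots,C_k$ be disjoint horoball neighborhoods of some of its cusps, and let $A_i=\operatorname{area}(\partial C_i)$. Let $s_i$ be a slope on $\partial C_i$ of length $\ell_i>2\pi$. By the $2\pi$-theorem [BH] and geometrization, $N=M(s_1,\dots,s_k)$ is hyperbolic. Put
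$$\ell=\min_i\ell_i,\qquad \varepsilon=\Big(\frac{2\pi}{\ell}\Big)^2,\qquad Q=\pi^2\sum_i\frac{A_i}{\ell_i^2},\qquad \Delta V=\operatorname{vol}(M)-\operatorname{vol}(N).$$
The number $Q$ does not depend on the sizes of the $C_i$.

### Previous results

* Neumann and Zagier [NZ] proved that $\Delta V\sim Q$ for fixed $M$, as the slopes become long.
* Hodgson and Kerckhoff [HK1, HK2] made this effective when $\sum A_i/\ell_i^2<7.5832^{-2}$ (with $7.515$ for one cusp). In the range of [HK2] one has $\Delta V\le0.198$. No lower bound on $\ell$ implies their hypothesis.
* Futer, Kalfagianni and Purcell [FKP, Theorem 1.1] proved that, for all $\ell>2\pi$,
$$\operatorname{vol}(N)\ge(1-\varepsilon)^{3/2}\operatorname{vol}(M).\tag{1}$$
To my knowledge this has remained the best lower bound under this hypothesis. It allows a loss proportional to the whole volume of $M$.
* Viaggi [V] recently proved a bound in the opposite direction, $\Delta V\ge\frac12Q(1-c\pi^2/\ell^2)$ for $\ell>\sqrt c\,\pi$, where $c$ is universal. He also bounds the volume gained by drilling a geodesic, in terms of its length and tube radius in the closed manifold.
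* Hamenstädt and Jäckel [HJ] control the filled metric for many cusps, with ineffective constants and under a sparseness hypothesis.

### New results

**Theorem A.** *If $\ell>2\pi$, then*
$$\frac{\ell^2}{\ell^2+3\pi^2}\,Q\ \le\ \Delta V\ \le\ 37\,Q.$$
*If moreover $\ell^2>8\pi^2$, then*
$$\Delta V\le\frac{\ell^2}{\ell^2-8\pi^2}\,Q.\tag{2}$$

Thus $\Delta V=Q\,(1+O(\ell^{-2}))$ with an absolute implied constant. There is no restriction on the volume, the cusp areas or the number of cusps. By [NZ], the leading term is sharp for every $M$. In the Hodgson–Kerckhoff range, their estimates may still be numerically better when the cusp area is small.

**Theorem B.** *If $\ell>2\pi$, then*
$$\frac{\operatorname{vol}(N)}{\operatorname{vol}(M)}\ \ge\ \max\Big\{\,1-\varepsilon,\ \ 0.78\,(1-\varepsilon)^{3/4},\ \ 10^{-3}\Big\}.$$

This is strictly stronger than (1) for every $\ell>2\pi$.

Here are two consequences. Böröczky's packing theorem [B] gives $\sum\operatorname{vol}(C_i)\le\delta_0\operatorname{vol}(M)$, where $\delta_0=0.8532\ldots<6/7$. Since $\operatorname{vol}(C_i)=A_i/2$, (2) gives
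$$\frac{\Delta V}{\operatorname{vol}(M)}\le\frac{2\pi^2\delta_0}{\ell^2-8\pi^2}.$$
The coefficient $2\pi^2\delta_0\approx16.8$ replaces the coefficient $6\pi^2\approx59.2$ coming from (1). It is optimal, because the figure-eight knot complement has cusp density $\delta_0$.

Second, [FKP, Theorem 1.2] concerns links $K$ with a prime, twist-reduced diagram having $\mathrm{tw}\ge2$ twist regions of at least 7 crossings each. Its proof exhibits $S^3\setminus K$ as a filling with $\ell\ge\sqrt{50}$ and $\operatorname{vol}(M)\ge7.327(\mathrm{tw}-1)$. Theorem B gives $\operatorname{vol}(S^3\setminus K)>1.77(\mathrm{tw}-1)$, in place of $0.70735(\mathrm{tw}-1)$.

### Method

As in [BH, FKP], we replace the cusps by solid tori. We then compare volumes by the barycenter method of Besson, Courtois and Gallot [BCG], in a pointwise form (compare Connell and Wang [CW]). There are three further ingredients.

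1. The Jacobian estimate needs only the *determinant* of the shape operator of a geodesic sphere, and it works for metric connections with torsion (§3).
2. The filled manifold carries such a connection with curvature exactly $-1$. The error is quadratic in the torsion and decays integrably away from the solid tori (§4). This construction was suggested by the cross curvature tensor of Chow and Hamilton [CH] and the definite connections of Fine and Panov [FP].
3. Near $\ell=2\pi$ the torsion is too large. There we use a Riemannian metric and a stability estimate for the Jacobian (§§5–6).

The lower bound for $\Delta V$ (§7) follows the scalar curvature strategy of [AST] and [V].

## 2. Set-up

**Reduction to closed $N$.** If some cusps are unfilled, choose small neighborhoods of them and fill them along slopes whose lengths tend to infinity. Eventually $\ell$ is unchanged. The new values of $Q$ tend to the old one, and the volumes tend to $\operatorname{vol}(N)$ by Thurston's Dehn surgery theorem [T]. So we may assume that $N$ is closed.

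**Models.** A *model* is a pair of smooth functions $f_1,f_2$ on an interval $[r_0,0]$ such that:

* both are positive, except that $f_1(r_0)=0$, and $f_1'(r_0)>0$;
* $f_1=f_2=e^r$ near $0$;
* near $r_0$, $f_1$ is an odd and $f_2$ an even function of $r-r_0$.

Its *length* is $\ell_*=2\pi/f_1'(r_0)$, and its *volume ratio* is $\nu=2\int f_1f_2\,dr$.

Suppose $\ell_*<\ell$. Shrink each $C_i$ until $s_i$ has length $\ell_*$. Let $C$ be the union of the shrunken cusps and let $M_0=M\setminus C$. Then
$$W:=\operatorname{vol}(C)=\frac{\ell_*^2}{2\pi^2}\,Q.$$
Take Euclidean coordinates $(x_1,x_2)$ on each torus of $\partial C$, with $\partial_1$ parallel to the slope. Replace the cusp by the solid torus with metric
$$dr^2+f_1^2\,dx_1^2+f_2^2\,dx_2^2,\qquad r_0\le r\le0.$$
The cone angle at the core is $\ell_*f_1'(r_0)=2\pi$. So we get a smooth metric $g$ on $N=M_0\cup V$, where the union $V$ of the solid tori has volume $\nu W$. On $V$ we use the orthonormal frame $e_1=\partial_1/f_1$, $e_2=\partial_2/f_2$, $e_3=\partial_r$. The notation $\operatorname{vol}(N)$ always refers to the hyperbolic metric $g_0$.

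**Limits.** Our constructions give sequences of models whose lengths tend to a prescribed $\ell'$. We use them for $\ell'<\ell$, pass to the limit, and then let $\ell'\uparrow\ell$. The resulting bounds are continuous in $\ell'$. Except in §6, we therefore evaluate them at $\ell'=\ell$, where $W=2Q/\varepsilon$.

**Unfolding.** For $x\in M_0$ let $d(x)$ be the distance from $x$ to $\partial C$. Lift $x$ to $\mathbb H^3$, and let $d_j(x)$ be the distances to the horoballs covering $C$, so that $d=\min_j d_j$. For measurable $\phi\ge0$,
$$\int_{M_0}\phi(e^{2d})\ \le\ \int_{M_0}\sum_j\phi(e^{2d_j})\ \le\ W\int_1^\infty\phi(z)\,dz.\tag{3}$$
Indeed, the terms belonging to one cusp unfold to an integral over part of the quotient of $\mathbb H^3$ by that cusp group. In this quotient, enlarging the cusp by distance $d$ multiplies its volume by $e^{2d}$.

## 3. A barycenter inequality for metric connections

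Let $\nabla$ be a connection on $TN$ preserving $g$, with torsion $T$ and curvature $R$. Lift everything to the universal cover $X$. Geodesics and exponential maps are those of $\nabla$.

Consider a variation through unit-speed geodesics, with velocity $v$ and variation field $J$. Then $\nabla_Jv\perp v$, and
$$\nabla_vJ=\nabla_Jv+T(v,J),\qquad \nabla_v\nabla_Jv=R(v,J)v.$$
Trivialize $v^\perp$ by parallel transport, and set $\mathcal T\xi=T(v,\xi)^\perp$ and $\mathcal R\xi=R(v,\xi)v$. For geodesics leaving a fixed point, $J^\perp=Y\xi$ and $\nabla_Jv=P\xi$ for a constant vector $\xi$, where
$$Y'=P+\mathcal TY,\qquad P'=\mathcal RY,\qquad Y(0)=0,\quad P(0)=I.$$
While $Y$ is invertible, $U=PY^{-1}$ satisfies
$$U'=\mathcal R-U^2-U\mathcal T,\qquad U(t)=t^{-1}I-\tfrac12\mathcal T(0)+O(t)\quad(t\to0).\tag{4}$$
Let $S$ be the symmetric part of $U$. Call $\nabla$ *admissible* if the following hold.

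* **(H1)** Every $\exp_p:T_pX\to X$ is a diffeomorphism. For $x\ne p$, we then write $v_p(x)$ for the unit velocity at $x$ of the geodesic from $p$.
* **(H2)** For fixed $p,p'$, we have $|v_p(x)-v_{p'}(x)|\to0$ as $x\to\infty$.
* **(H3)** $S(t)>0$ and $|U(t)|\le\mathrm{const}\cdot(1+1/t)$ for all $t>0$, with one constant for all geodesics.

The Levi-Civita connection of a negatively curved metric on $N$ is admissible, by the Cartan–Hadamard theorem and standard comparison.

The endomorphism $\nabla v_p$ kills $v_p$ and equals $U$ on $v_p^\perp$. Its symmetric part $S_p(x)$ is $S$ extended by zero. The symbol $\det S$ always means the $2\times2$ determinant.

For $s>2$ and $y\in X$, consider the probability measure
$$d\mu_y(p)=c_s\,e^{-s\,d_{g_0}(y,p)}\,d\mathrm{vol}_{g_0}(p).$$
Let $w_p(y)$ be the $g_0$-unit vector at $y$ pointing along the hyperbolic geodesic to $p$. Since $(X,g_0)=\mathbb H^3$, the constant $c_s$ is independent of $y$, and $w_p(y)$ is uniformly distributed on the unit sphere.

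Given $x$ and $y$, identify $(T_xX,g)$ and $(T_yX,g_0)$ isometrically with $\mathbb R^3$. Write $v=v_p(x)$, $w=w_p(y)$, and $\mathbb E$ for integration against $\mu_y$. Set
$$K=\mathbb E[S_p(x)],\qquad G=\mathbb E[vw^{\mathsf T}].$$
The matrix $K$ is positive definite, because the points $p$ for which $v_p(x)$ lies on a given line form a null set.

**Proposition 1.** *Let $\nabla$ be admissible and let $\rho:N\to[0,1]$ be measurable. Suppose that for all $x,y,s$,*
$$8\rho(x)\,|\det G|\le\det K.\tag{5}$$
*Then $\operatorname{vol}(N)\ge\int_N\rho\,d\mathrm{vol}_g$.*

*Proof.* Let $Z(x,y)=\int v_p(x)\,d\mu_y(p)\in T_xX$. By (H3), $|\nabla v_p(x)|\le\mathrm{const}\cdot(1+1/d_g(p,x))$. This singularity is locally uniformly integrable. So $Z$ is $C^1$ and may be differentiated under the integral sign. Hence $\partial_yZ=sG$, and $\nabla_xZ$ has symmetric part $K$. In particular,
$$\det\nabla_xZ\ge\det K>0.$$
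Thus every zero of the vector field $Z(\cdot,y)$ is nondegenerate and has index $+1$.

Fix a point $o$. By (H2) and dominated convergence, $|Z(x,y)-v_o(x)|\to0$ as $x\to\infty$. Outside a compact set, $Z(\cdot,y)$ is therefore homotopic to $v_o$ through nonvanishing fields. The field $v_o$ is radial in the chart $\exp_o$, so the indices add up to 1. Thus $Z(\cdot,y)$ has exactly one zero $F(y)$.

By the implicit function theorem, $F:(X,g_0)\to(X,g)$ is $C^1$, and $|\operatorname{Jac}F|\le s^3|\det G|/\det K$. The map $F$ commutes with the deck group. It descends to a self-map of $N$ that is homotopic to the identity, hence surjective. The area formula and (5) give
$$\int_N\rho\,d\mathrm{vol}_g\le\int_N(\rho\circ F)\,|\operatorname{Jac}F|\,d\mathrm{vol}_{g_0}\le(s/2)^3\operatorname{vol}(N).$$
Let $s\downarrow2$. ∎

**Lemma 2.** *If $\det S\ge m\ge0$ for all geodesic segments ending at $x$, then $\det K\ge8m^{3/2}|\det G|$.*

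*Proof.* Let $B=(\det K)^{1/3}K^{-1}$, so that $\det B=1$. The restriction of the quadratic form $B$ to $v^\perp$ has determinant $\langle B^{-1}v,v\rangle$. The arithmetic–geometric mean inequality on $v^\perp$ gives
$$3(\det K)^{1/3}=\mathbb E\operatorname{tr}(BS_p)\ge2\sqrt m\;\mathbb E|B^{-1/2}v|.$$
Choose an orthogonal matrix $O$ such that $B^{-1/2}GO^{\mathsf T}$ is symmetric and nonnegative. Then
$$3|\det G|^{1/3}\le\operatorname{tr}(B^{-1/2}GO^{\mathsf T})=\mathbb E\langle B^{-1/2}v,Ow\rangle\le\mathbb E|B^{-1/2}v|.$$
Combine the two inequalities. ∎

## 4. Connections of curvature −1

### 4.1. Construction

Fix $b\in(0,1)$. Define $\lambda=\lambda(b)$ by
$$\lambda=\int_0^1\frac{2b\,d\kappa}{1+2b\kappa-\kappa^2}=\frac{b}{\sqrt{1+b^2}}\log\frac{1+b+\sqrt{1+b^2}}{1+b-\sqrt{1+b^2}},$$
and put $r_b=-\lambda/2b$. Let $\sigma(r)$ be smooth and compactly supported in $(r_b,0)$, with $0\le\sigma\le2b$. We will let $\sigma\to2b\cdot\mathbf 1_{(r_b,0)}$ in $L^1$. Solve
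$$p_1'=f_1,\quad f_1'=p_1+\sigma f_1,\qquad p_2'=f_2,\quad f_2'=p_2-\sigma f_2,$$
with all four functions equal to 1 at $r=0$. Put $E=\exp\int_r^0\sigma$. Uniqueness of solutions gives $p_2=Ef_1$ and $f_2=Ep_1$. Hence
$$p_1p_2=f_1f_2=:\varphi.$$

First consider the limiting system, in which $\sigma=2b$ on $(r_b,0)$. The ratio $\kappa=f_1/p_1$ satisfies $\kappa'=1+2b\kappa-\kappa^2$ and $\kappa(0)=1$. So $p_1>0$ on $[r_b,0]$, and the first zero of $f_1$ to the left of $0$ is a simple zero at $r_b$.

We have $\varphi'=p_1f_2+f_1p_2$. Differentiating shows that
$$p_1f_2-f_1p_2=2b(1-\varphi),\qquad \varphi''=4(1+b^2)\varphi-4b^2.$$
At $r_b$, the first identity gives $\varphi'=p_1f_2=e^\lambda p_1^2=2b$. Integrating the second, with $\varphi'(0)=2$, we find
$$\varepsilon(b):=p_1(r_b)^2=2be^{-\lambda},\qquad \nu_b:=2\int_{r_b}^0\varphi\,dr=\frac{1-b+b\lambda}{1+b^2}.\tag{6}$$
Since $\varphi'=(\kappa+\kappa^{-1})\varphi\ge2\varphi$, we have $\nu_b\le1$. Also
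$$\log\varepsilon(b)=-2\int_{r_b}^0\kappa\,dr=-\int_0^1\frac{2\kappa\,d\kappa}{1+2b\kappa-\kappa^2}.$$
The integral formulas show that $\lambda$ and $\varepsilon(b)$ increase with $b$. Moreover,
$$\varepsilon(0^+)=0,\qquad \varepsilon(0.45)=0.4002\ldots,\qquad \varepsilon(0.75)=0.5119\ldots.$$

Now take a smooth $\sigma$ close to the limit. By continuous dependence, $f_1$ has a simple first zero $r_0$ near $r_b$. Since $\sigma\le2b$, comparison in the equation $\kappa'=1+\sigma\kappa-\kappa^2$ gives $r_0\le r_b$. Thus $\sigma=0$ near $r_0$, and there $f_1$ and $f_2$ are multiples of $\sinh(r-r_0)$ and $\cosh(r-r_0)$. So $(f_1,f_2)$ is a model. Its length $2\pi/p_1(r_0)$ tends to $2\pi/\sqrt{\varepsilon(b)}$, and its volume ratio tends to $\nu_b$.

Define a metric connection on $V$, away from the cores, by
$$\nabla_{\partial_i}e_3=p_ie_i,\qquad\nabla_{\partial_i}e_i=-p_ie_3\qquad(i=1,2),$$
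with all other derivatives of the frame along $\partial_1,\partial_2,\partial_r$ equal to zero. Its torsion is
$$T(e_3,e_1)=\sigma e_1,\qquad T(e_3,e_2)=-\sigma e_2,\qquad T(e_1,e_2)=0.$$
So it is the Levi-Civita connection near the cores and near $\partial V$. We extend it over the rest of $N$ by the Levi-Civita connection.

Up to skew-symmetries, its only nonzero curvature components are
$$R(\partial_r,\partial_i)e_3=p_i'e_i=f_ie_i,\qquad R(\partial_1,\partial_2)e_1=p_1p_2\,e_2=f_1f_2\,e_2.$$
This is the curvature tensor of constant curvature $-1$. Therefore $\mathcal R=I$ along every geodesic.

Orient by the frame. Then $T(v,\xi)=\sigma\Sigma(v\times\xi)$, where $\Sigma$ swaps $e_1$ and $e_2$ and kills $e_3$. The map $\Sigma$ is symmetric with eigenvalues $1,0,-1$. By interlacing, its compression to $v^\perp$ has eigenvalues $\mu_+\in[0,1]$ and $\mu_-\in[-1,0]$.

Identify $v^\perp$ with $\mathbb C$, so that $v\times\zeta=i\zeta$. With $\theta=\sigma(\mu_++\mu_-)/2$ and $|\tau|=\sigma(\mu_+-\mu_-)/2$, we obtain
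$$\mathcal T\zeta=i\theta\zeta+\tau\bar\zeta,\qquad|\theta|\le b,\qquad|\theta|+|\tau|\le2b.\tag{7}$$
In particular $\operatorname{tr}\mathcal T=0$.

### 4.2. The Riccati equation

Put
$$a_0=\frac{b(1+b)}2,\qquad\omega_0=\sqrt{1-a_0^2},\qquad\gamma_0=\frac{1-\omega_0}{1+\omega_0}.$$

**Lemma 3.** *The connection is admissible, and $\det S\ge\omega_0^2$ always. For geodesic segments ending at $x\in M_0$,*
$$(\det S)^{3/2}\ge1-6\gamma_0e^{-4d(x)}.$$

*Proof.* **Step 1: invariant bounds.** Write
$$U\zeta=(u+ia)\zeta+\beta\bar\zeta,\qquad u,a\in\mathbb R,\quad \beta\in\mathbb C.$$
The eigenvalues of $S$ are $u\pm|\beta|$, and $D:=\det U=\det S+a^2$. Work on the maximal interval $(0,t_*)$ on which $Y$ is invertible and $S>0$. Equations (4) and (7) give
$$\begin{aligned}
D'&=2u(1-D),\\
u'&=1+D-2u^2+\theta a-\operatorname{Re}(\beta\bar\tau),\\
a'&=-2ua-\theta u-\operatorname{Im}(\beta\bar\tau),\\
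\beta'&=-2u\beta-(u+ia)\tau+i\theta\beta.
\end{aligned}$$
Since $D>1$ near $t=0$, the first equation gives $D>1$ throughout.

Let $q=|\beta|/u<1$. Then $q(0^+)=0$ and $D=u^2(1-q^2)+a^2$. Where $\beta\ne0$, write $\tau\bar\beta/|\beta|=\tau_1+i\tau_2$. Then $|\beta|'=-2u|\beta|-u\tau_1+a\tau_2$, and so
$$uq'=-q(1+D)-(1-q^2)u\tau_1+a\tau_2-q\theta a.$$
We have $(1-q^2)^2u^2+a^2\le D$. The Cauchy–Schwarz inequality and (7) therefore give
$$uq'\le-q(1+D)+(|\tau|+|\theta|)\sqrt D\le(1+D)(b-q).$$
Hence $q\le b$.

Next, $|a(0^+)|\le b/2$ by (4), and $|\theta|+b|\tau|\le(1-b)b+2b^2=2a_0$ by (7). Where $a\neq0$,
$$|a|'\le u\big(-2|a|+|\theta|+b|\tau|\big)\le2u(a_0-|a|).$$
Hence $|a|\le a_0$. It follows that
$$u^2\ge\det S\ge1-a^2\ge\omega_0^2,\qquad S\ge(1-b)\,\omega_0I.$$
Finally,
$$u'\le1-u^2+a^2+|\theta a|+|\beta\tau|\le4-(u-1)^2,$$
so $u\le1+2\coth2t\le3+1/t$. These bounds and the linear equation $Y'=(U+\mathcal T)Y$ show that $t_*=\infty$ and that (H3) holds.

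**Step 2: (H1) and (H2).** The positive constants in this step are independent of the geodesic. By compactness of $N$, there is $t_0>0$ with $|Y(t)-tI|\le t/2$ on $[0,t_0]$.

Let $j=Y\xi$. For $t\ge t_0$, Step 1 shows that $|j|$ and $|P\xi|=|Uj|$ are uniformly comparable. Since $P'=Y$, we have
$$(|P\xi|^2)'=2\langle Sj,j\rangle\ge c\,|P\xi|^2\qquad(t\ge t_0).$$
Therefore $|j(t)|\ge c_1e^{c_2(t-t')}|j(t')|$ whenever $0\le t'\le t$. Consequently,
$$|j(t)|\ge c_3t|\xi|,\qquad|j(t)|\ge c_3\int_0^t|j|.$$
The full variation field is $j+nv$, where $n(0)=0$ and $n'=\langle T(v,j),v\rangle$. Thus $|n|\le2|j|/c_3$.

The differential of $\exp_p$ at $tv(0)$ sends $\alpha v(0)+\xi$ to $(\alpha+n/t)v+j/t$. By the preceding estimates, it is uniformly bounded below. So $\exp_p^*g$ is a complete metric, and $\exp_p$ is a covering of the simply connected space $X$. This proves (H1).

Reversing geodesics gives $v_p(x)=-\exp_x^{-1}(p)/|\exp_x^{-1}(p)|$. The derivative of this expression in $p$ has norm at most $1/(c_3t)\le1/(c_3d_g(x,p))$. Integrating along a fixed path from $p$ to $p'$ proves (H2).

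**Step 3: decay in $M_0$.** In $M_0$ the torsion vanishes, so $a'=-2ua$. Put $\omega=\sqrt{1-a^2}\le u$. Then $\omega'=2ua^2/\omega\ge2(1-\omega^2)$. So $\gamma=(1-\omega)/(1+\omega)$ satisfies $\gamma'\le-4\gamma$.

If a segment ending at $x$ lies entirely in $M_0$, then $a\equiv0$. Otherwise its final portion of length $d(x)$ lies in $M_0$, and $\gamma\le\gamma_0$ at the start of that portion. In both cases $\gamma\le\gamma_0e^{-4d(x)}$ at $x$. Finally,
$$(\det S)^{3/2}\ge\omega^3\ge1-3(1-\omega)\ge1-6\gamma.\qquad∎$$

By Lemmas 2 and 3, Proposition 1 applies with $\rho=\omega_0^3$ on $V$ and $\rho=\max\{\omega_0^3,\,1-6\gamma_0e^{-4d}\}$ on $M_0$. By (3), $\int_{M_0}e^{-4d}\le W$. Passing to the limit gives the following.

**Proposition 4.** *If $\varepsilon=\varepsilon(b)$ with $0<b<1$, then*
$$\Delta V\le\frac{2Q}{\varepsilon}\big(1-\omega_0^3\nu_b+6\gamma_0\big),\qquad\operatorname{vol}(N)\ge\omega_0^3\nu_b\operatorname{vol}(M).$$

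### 4.3. Proof of (2)

Here $\varepsilon<1/2$, so $\varepsilon=\varepsilon(b)$ for some $b<3/4$. Then $\omega_0>3/4$, and so
$$6\gamma_0=\frac{6a_0^2}{(1+\omega_0)^2}\le2a_0^2,\qquad 1-\omega_0^3\le\tfrac32a_0^2,\qquad 0\le1-\nu_b\le b(1-\lambda)+b^2.$$
Put $\Phi=1+\frac78(1+b)^2$. Adding these bounds gives
$$1-\omega_0^3\nu_b+6\gamma_0\le b(1-\lambda+b\Phi)\le be^{-\lambda+b\Phi}=\tfrac\varepsilon2\,e^{b\Phi}.$$
Hence $\Delta V\le Qe^{b\Phi}$. It remains to prove $b\Phi\le-\log(1-2\varepsilon)$. By (6), this is equivalent to
$$\frac{\Phi e^\lambda}4\le\frac{-\log(1-2\varepsilon(b))}{2\varepsilon(b)}.\tag{8}$$
Both sides increase with $b$. So on each interval it suffices to compare the left side at the right endpoint with the right side at the left endpoint. The closed formula for $\lambda$ gives:

| range of $b$ | left side at most | right side at least |
|---|---|---|
| $(0,\,0.2]$ | 0.93 | 1 |
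| $[0.2,\,0.3]$ | 1.18 | 1.37 |
| $[0.3,\,0.4]$ | 1.45 | 1.58 |
| $[0.4,\,0.5]$ | 1.76 | 1.84 |
| $[0.5,\,0.6]$ | 2.11 | 2.20 |
| $[0.6,\,0.75]$, with $\varepsilon(b)<1/2$ | 2.70 | 2.79 |

This proves (8). Thus $\Delta V\le Q/(1-2\varepsilon)$, which is (2). ∎

### 4.4. The bound $1-\varepsilon$ of Theorem B when $\varepsilon\le0.4$

Now $b<0.45$. Put $c=\omega_0^3/(1+b^2)$ and $\delta=1-c$. Then
$$0\le\delta\le b\cdot\frac b{1+b^2}\Big(1+\tfrac38(1+b)^2\Big)\le0.67\,b<1-\log2.$$
It follows that $c\log(2/c)\ge(1-\delta)(\log2+\delta)\ge\log2$. Using (6) and minimizing over all real $\lambda$, we get
$$\omega_0^3\nu_b+\varepsilon=c(1-b+b\lambda)+2be^{-\lambda}\ge c+bc\log\frac2c\ge1-0.67b+b\log2\ge1.$$
Proposition 4 now gives $\operatorname{vol}(N)\ge(1-\varepsilon)\operatorname{vol}(M)$.

## 5. Negatively curved models and Theorem B

Fix $h\in(0,1)$. Choose a smooth function $k(r)\in[h,1]$ that equals 1 near $0$ and equals $h$ for $r\le-\delta$. Solve
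$$f_1''=kf_1,\qquad\frac{f_2'}{f_2}=\frac{f_1}{f_1'},\qquad f_1(0)=f_1'(0)=f_2(0)=1.$$
As $\delta\to0$, $f_1$ converges in $C^1$ on compact intervals to
$$f=\cosh(\sqrt h\,r)+h^{-1/2}\sinh(\sqrt h\,r).$$
This function has a negative zero and satisfies $(f')^2=1-h+hf^2$. The function $f_2$ converges to $(f')^{1/h}$.

For small $\delta$ we therefore get a model. The parity conditions hold because $k$ is constant near the zero of $f_1$. The length tends to $2\pi/\sqrt{1-h}$. Substituting $z=1-f^2$ shows that the volume ratio tends to
$$\nu(h)=\int_0^1(1-hz)^{\frac{1-h}{2h}}\,dz=\frac2{1+h}\Big(1-(1-h)^{\frac{1+h}{2h}}\Big)\le1.\tag{9}$$

We use the Levi-Civita connection. The curvature operator is diagonal in our frame [BH], with sectional curvatures
$$K_{13}=-\frac{f_1''}{f_1}=-k,\qquad K_{12}=-\frac{f_1'f_2'}{f_1f_2}=-1,\qquad K_{23}=-\frac{f_2''}{f_2}=-1-(1-k)\Big(\frac{f_1}{f_1'}\Big)^2\le-1.$$
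So the connection is admissible.

For a unit vector $v$ at $x\in M_0$, let $d^*(v)\in[d(x),\infty]$ be the time at which the ray with initial vector $-v$ first reaches $V$.

**Lemma 5.** *We always have $\det S\ge\sqrt h$. For a segment ending at $x\in M_0$ with velocity $v$,*
$$\det S\ge\tanh d^*(v),\qquad S\ge\tanh d^*(v)\cdot I.$$

*Proof.* Put $k=1$ on $M_0$. The curvature formulas give
$$\mathcal R\ge\mathcal R_0:=I-(1-k)(e_2\times v)(e_2\times v)^{\mathsf T}.$$
Here $hI\le\mathcal R_0\le I$ and $\operatorname{tr}\mathcal R_0\ge1+k$. Let $U_0'=\mathcal R_0-U_0^2$ with $U_0(0)=I$. Matrix Riccati comparison [EH] gives $\sqrt h\,I\le U_0\le I$ and $S=U\ge U_0$.

Let $u_1,u_2\le1$ be the eigenvalues of $U_0$, and put $\psi=u_1+u_2-1$. Then $u_i\ge\psi$. Since $(1-u_1)(1-u_2)\ge0$, we also have $u_1u_2\ge\psi$ and $u_1^2+u_2^2\le1+\psi^2$. Hence
$$\psi'\ge k-\psi^2,\qquad\psi(0)=1.$$
So $\psi\ge\sqrt h$ always, and $\psi\ge\tanh t$ after a time $t$ spent continuously in $M_0$. If the whole segment lies in $M_0$, then $\psi\equiv1$. The claims follow. ∎

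*Proof of Theorem B.* Apply Proposition 1 with $\rho=h^{3/4}$ and pass to the limit. With $h=1-\varepsilon$, we get
$$\operatorname{vol}(N)\ge h^{3/4}\nu(h)\operatorname{vol}(M).$$
The logarithm of the integrand in (9) is
$$-\frac z2+\frac12\sum_{n\ge1}h^n\Big(\frac{z^n}n-\frac{z^{n+1}}{n+1}\Big).$$
Thus $\nu$ is increasing and convex in $h$. In particular $\nu(h)\ge2(1-e^{-1/2})>0.78$, which gives the second bound.

The function $\nu(h)-h^{1/4}$ is convex and tends to 0 as $h\to1$. It is positive at $h=0.6$, since
$$\nu(0.6)=1.25\,(1-0.4^{4/3})>0.881>0.6^{1/4}.$$
So it is positive on $(0,0.6]$. This gives the bound $1-\varepsilon$ for $\varepsilon\ge0.4$, and §4.4 covers the remaining values.

For the third bound, take $\rho=0$ on $V$ and $\rho=\tanh^{3/2}d$ on $M_0$. By (3) and Böröczky's theorem, $C\cup\{e^{2d}\le z\}$ has volume at most $Wz\le\frac67z\operatorname{vol}(M)$. Put $\phi(z)=\big(\frac{z-1}{z+1}\big)^{3/2}$. Then
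$$\frac{\operatorname{vol}(N)}{\operatorname{vol}(M)}\ge\int_1^{7/6}\phi'(z)\Big(1-\frac{6z}7\Big)dz=\frac67\int_1^{7/6}\phi(z)\,dz\ge\frac2{35}\,13^{-3/2}>10^{-3}.\qquad∎$$

## 6. The bound $\Delta V\le37Q$

We keep the models of §5. The loss $1-\tanh^{3/2}d$ has order $e^{-2d}$, which just fails to be integrable in (3). To improve it, we use that $w$ is uniformly distributed and that a distant horoball is visible in few directions.

**Lemma 6.** *If $x\in M_0$ and $e^{2d(x)}\ge600$, then*
$$\det K\ge8|\det G|\Big(1-60\sum_je^{-4d_j(x)}\Big).$$

*Proof.* Put $H=\mathbb E[vv^{\mathsf T}]$ and $\eta=1-\tanh d^*(v)$. Then $0\le\eta\le2e^{-2d^*(v)}\le1/300$. By Lemma 5,
$$K\ge\mathbb E\big[(1-\eta)(I-vv^{\mathsf T})\big].\tag{10}$$
The matrix $I-H$ is positive definite, for the same reason as $K$. Let $\Lambda=8|\det G|/\det(I-H)$. If $\Lambda\le0.99$, then (10) gives
$$\det K\ge(1-\tfrac1{300})^3\det(I-H)\ge8|\det G|.$$
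So assume $\Lambda>0.99$.

**Step 1: $v$ is nearly a linear function of $w$.** Put $L=3G$. Since $\mathbb E[ww^{\mathsf T}]=I/3$,
$$\Xi:=\mathbb E\big[(v-Lw)(v-Lw)^{\mathsf T}\big]=H-\tfrac13LL^{\mathsf T}\ge0.$$
As $L$ is invertible, so is $H$, and
$$\Lambda^2=\frac{64\det H}{27\det(I-H)^2}\cdot\det(I-H^{-1}\Xi).\tag{11}$$
Let $h_1,h_2,h_3$ be the eigenvalues of $H$. Their sum is 1. Let $E_2,E_3$ be their second and third elementary symmetric functions. Since $E_2/E_3=\sum1/h_i\ge9$, we have $\det(I-H)=E_2-E_3\ge\frac89E_2$.

The numbers $\xi_i=E_3/(E_2h_i)$ add up to 1, and the first factor in (11) is at most
$$\frac{3E_3}{E_2^2}=1-\frac32\sum_i\Big(\xi_i-\frac13\Big)^2.$$
The second factor is at most 1, and $\Lambda^2>0.98$. Hence
$$\Big(\xi_i-\frac13\Big)^2\le\frac23\sum_n\Big(\xi_n-\frac13\Big)^2<\frac49\cdot0.02<\frac1{81}.$$
So all ratios $h_i/h_n$ are less than 2, and $\frac15I\le H\le\frac12I$.

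Let $\zeta=\operatorname{tr}\Xi=\mathbb E|v-Lw|^2$. The second factor in (11) is at most $\exp(-\operatorname{tr}H^{-1}\Xi)\le e^{-2\zeta}$. Therefore
$$\Lambda\le e^{-\zeta},\qquad\zeta<0.011,\qquad LL^{\mathsf T}\ge3(0.2-0.011)I>\tfrac9{16}I.\tag{12}$$

**Step 2: the mean of $\eta$.** Put $r_j=e^{-d_j(x)}$. The unit vectors $v$ for which the ray in $\mathbb H^3$ with initial vector $-v$ meets the $j$-th horoball form a spherical cap of angular radius $\arcsin r_j$. This cap lies in a Euclidean ball of radius $r_j$; call its center $c_j$.

If $\eta(v)>0$, let $j$ index the first horoball met. Then $|v-c_j|\le r_j$ and $\eta\le2r_j^2$. Either $|v-Lw|\ge3r_j$, or else $|Lw-c_j|\le4r_j$. So in all cases,
$$4\eta\le\tfrac89|v-Lw|^2+\sum_j8r_j^2\,\mathbf 1_{\{|Lw-c_j|\le4r_j\}}.$$
By (12), the $j$-th event confines $w$ to a ball of radius $\varrho=16r_j/3$, where $\varrho^2<0.05$. Since $w$ is uniform on the sphere, its probability is at most
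$$\tfrac12\big(1-\sqrt{1-\varrho^2}\big)\le\varrho^2/3.9\le7.5\,r_j^2.$$
Writing $\bar\eta=\mathbb E\eta$, we obtain
$$4\bar\eta\le\tfrac89\zeta+60\sum_jr_j^4.\tag{13}$$

**Step 3: conclusion.** The matrix $\mathbb E[\eta(I-vv^{\mathsf T})]$ lies between $0$ and $I-H$ and has trace $2\bar\eta$. Also $(I-H)^{-1}\le2I$. Since $\det(I-A)\ge1-\operatorname{tr}A$ for $0\le A\le I$, (10) gives
$$\det K\ge(1-4\bar\eta)\det(I-H).$$
Using (12), (13) and $1-4\bar\eta>8/9$, we conclude that
$$\frac{\det K}{8|\det G|}\ge(1+\zeta)(1-4\bar\eta)\ge1-4\bar\eta+\tfrac89\zeta\ge1-60\sum_jr_j^4.\qquad∎$$

Now apply Proposition 1 with
$$\rho=\begin{cases}0&\text{on }V,\\ \tanh^{3/2}d&\text{on }M_0\cap\{e^{2d}<600\},\\ \max\{0,\ 1-60\sum_je^{-4d_j}\}&\text{on }M_0\cap\{e^{2d}\ge600\}.\end{cases}$$
Condition (5) holds by Lemmas 2, 5 and 6. Since $1-\tanh^{3/2}d\le3/(e^{2d}+1)$, inequality (3) gives
$$\Delta V\le W\Big(1+\int_1^{600}\frac{3\,dz}{z+1}+\int_{600}^\infty\frac{60\,dz}{z^2}\Big)=W\,(1.1+3\log300.5)<18.3\,W.$$
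Finally, use models whose lengths tend to $2\pi$, by letting $h\to0$. Then $W\to2Q$, and so $\Delta V\le37Q$. ∎

## 7. The lower bound for $\Delta V$

We use the following consequence of Perelman's work (see [AST] and [KL, §93]): *if $g$ is a smooth metric on a closed hyperbolic 3-manifold $N$ with scalar curvature at least $-6$, then $\operatorname{vol}(N,g)\ge\operatorname{vol}(N)$.*

Put $k_i=f_i'/f_i$. The scalar curvature of a model is
$$-2\big(k_1'+k_2'+k_1^2+k_1k_2+k_2^2\big).\tag{14}$$
Fix $r_0<0$. Let $\chi(r)$ be smooth and nondecreasing, equal to 0 for $r\le-\delta$ and to 1 near $0$, where $0<\delta<|r_0|$. Define a model by $f_i(0)=1$ and
$$(k_1,k_2)=(1-\chi)\big(\coth(r-r_0),\tanh(r-r_0)\big)+\chi\cdot(1,1).$$
The bracket in (14) equals 3 for each of the two pairs being interpolated, and its quadratic part is convex. The extra term $\chi'\cdot(2-\coth-\tanh)$ produced by the interpolation is nonpositive. So the scalar curvature is at least $-6$, and hence $\Delta V\ge(1-\nu)W$.

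As $\delta\to0$, the length tends to $2\pi\sinh|r_0|$ and the volume ratio tends to $\tanh|r_0|$. When this length is $\ell$, the ratio is $(1+\varepsilon)^{-1/2}$. Therefore
$$\Delta V\ge\frac{2Q}\varepsilon\big(1-(1+\varepsilon)^{-1/2}\big)=\frac{2Q}{1+\varepsilon+\sqrt{1+\varepsilon}}\ge\frac Q{1+3\varepsilon/4}=\frac{\ell^2}{\ell^2+3\pi^2}\,Q.$$
Together with §4.3 and §6, this proves Theorem A. ∎
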